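\documentclass[a4paper,leqno,12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\codim}{codim}

\numberwithin{equation}{section}
\newcounter{para}[section]
\renewcommand{\thepara}{\thesection.\arabic{para}}
\newcommand{\nn}{\par\medskip\noindent\refstepcounter{para}{\bf\thepara.}\ }
\newcommand{\pf}{\par\medskip\noindent{\bf Proof.}\ }
\newcommand{\done}{\hfill$\Box$\par\medskip}

\begin{document}
\title{On abelian varieties whose periods lie in a number field}
\author{Claude}
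\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Siegel and Schneider showed that an abelian variety over $\Qb$ cannot have only
algebraic periods. Over larger fields such varieties exist, and the generalized
period conjecture predicts that many of them require a large transcendence
degree. This text proves that prediction, in qualitative form, for periods in a
fixed number field.

We show that over a field of finite transcendence degree the abelian varieties
of given dimension with periods in a given number field form finitely many
isogeny classes. The bound for the simple ones is explicit. In particular, the
values of $j$ and $j'$ at any $n$ inequivalent non-quadratic points of a number
field of degree $d$ generate a field of transcendence degree greater than
$\frac16(n/2)^{1/d}-\frac32$.

The two results from transcendence theory on which the proof depends are stated
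in an appendix.
\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{\bf Introduction}
\section*{Introduction}

Let $\tau_1,\dots,\tau_n$ be algebraic points of the upper half plane $\HH$ that
are not quadratic and are pairwise inequivalent under $\GL_2(\Q)^+$. The modular
analogue of the Lindemann--Weierstrass theorem predicts that the numbers
$j(\tau_i)$ and $j'(\tau_i)$ are algebraically independent. It is a special case
of Andr\'e's generalization of Grothendieck's period conjecture, see \cite{An}
and \cite{Be}. A first question is whether the transcendence degree of these
numbers grows with $n$ at all. The same question arises for abelian varieties of
any dimension with an algebraic period matrix.

The classical results concern one variety at a time. Siegel \cite{Si1} for
elliptic curves and Schneider \cite{Sc2} in general proved that an abelian
variety, its differentials and its periods cannot all be algebraic. Schneider
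\cite{Sc1} proved that each $j(\tau_i)$ is transcendental, and Cohen, Shiga and
Wolfart \cite{Co}, \cite{SW} extended this to higher dimension. The theorems of
Chudnovsky \cite{Ch} and Nesterenko \cite{Ne} give two algebraically independent
numbers among $E_2(\tau),E_4(\tau),E_6(\tau)$, and three if $\exp(2\pi i\tau)$
is included. These bounds do not grow when further points are added. The large
transcendence degrees obtained in \cite{P1} and \cite{Wa2} involve the
coordinates of many points of infinite order on an algebraic group, and so do
not apply to moduli and periods alone. We know of no published lower bound for
the values of $j$ and $j'$ at algebraic points that tends to infinity with $n$.

We answer the question for every number field and in every dimension.

\medskip\noindent
{\bf Main Theorem.} \emph{Let $K\subset\C$ be a number field of degree $d$, let
$\F\subset\C$ be an algebraically closed field of finite transcendence degree
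$t$ over $\Q$, and let $g\ge1$. Consider the abelian varieties of dimension $g$
over $\F$ that have an $\F$-basis of invariant differentials with all periods in
$K$. They form finitely many isogeny classes. The number of simple classes is
less than
$$
2\,(6t+9)^{dg(g+1)/2}.
$$}

\noindent
{\bf Corollary.} \emph{Let $\tau_1,\dots,\tau_n\in K\cap\HH$ be non-quadratic
and pairwise inequivalent under $\GL_2(\Q)^+$. Then each of the fields
$$
\Q\big(j(\tau_i),j'(\tau_i):1\le i\le n\big),\qquad
\Q\big(E_4(\tau_i),E_6(\tau_i):1\le i\le n\big)
$$
has transcendence degree greater than $\frac16(n/2)^{1/d}-\frac32$. If the
$\tau_i$ lie on an affine $\Q$-line in $K$, the transcendence degree is at least
$(n-5)/4$.}

\medskip
The conjectured value $2n$ remains open. Our method also gives nothing new for
the values of $j$ without those of $j'$.

\bigskip\noindent
{\bf Overview of the results and guide to the text}

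\medskip
In section 1 we attach fields of definition to lattices. For two lattices
$\Lambda_1,\Lambda_2\subset\C^h$ we consider \emph{correspondences}, that is,
subgroups $\Gamma\subset\Lambda_1\oplus\Lambda_2$ of rank $2h$ which project
injectively to both factors. The complex span $W$ of $\Gamma$ has dimension
$h+s$ with $0\le s\le h$, and we call $s$ the \emph{defect}. Correspondences of
defect zero come from isogenies.

Section 2 shows that products of many tori carry correspondences whose defect is
a small fraction of the dimension. For $\tau$ in the Siegel half space $\HH_g$
we put $\Lambda(\tau)=\Z^g+\tau\Z^g$.

\medskip\noindent
{\bf Theorem A.} \emph{Let $\tau_1,\dots,\tau_n\in\HH_g$ lie in an affine
$\Q$-subspace of $M_g(\C)$ of dimension $k\ge1$. Let $\delta\ge0$ be an integer
with $n\ge2\binom{\delta+k}{k}$. Then there are disjoint non-empty sets
$I_1,I_2\subset\{1,\dots,n\}$ of the same size such that the lattices
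$\Lambda_\nu=\bigoplus_{i\in I_\nu}\Lambda(\tau_i)$ in $\C^h$, $h=g|I_1|$, have
a correspondence of defect}
$$
s\le\frac{k}{\delta+k}\,h .
$$

In section 3 we use a correspondence to construct an auxiliary function. Suppose
that $B_\nu=\C^h/\Lambda_\nu$ are abelian varieties. The real span $V$ of
$\Gamma$ defines a compact real torus $V/\Gamma$, which is foliated by complex
leaves of real codimension $2s$. A theta function on $B_1\times B_2$ varies
slowly along these leaves. Hence few conditions suffice to make it very small on
$V$, and then on a ball in $W$.

\medskip\noindent
{\bf Theorem B.} \emph{Let $\Gamma$ be a correspondence of defect $s<h-1$. Let
$\theta_0,\dots,\theta_{2h}$ be normalized theta functions of an ample line
bundle on $B_1\times B_2$. There is $\gamma>0$ such that for every large $D$ one
has a non-zero form $P$ of degree $D$ with coefficients in $\{0,1,-1\}$ and}
$$
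\big|P(\theta_0(w),\dots,\theta_{2h}(w))\big|\le\exp\big(-\gamma D^{h/(s+1)}\big)
\qquad(w\in W,\ |w|\le1).
$$

The use of an auxiliary function that is small on a ball, without prescribed
zeros, is due to Waldschmidt \cite{Wa1}. Our count of conditions combines
Bernstein's inequality for functions of exponential type with Siegel's argument
of expanding at a point where the maximum is attained \cite{Si2}.

In section 4 we assume that the lattices are algebraic and that
$\Hom(B_1,B_2)=0$. We show that the auxiliary function has a non-zero derivative
along $W$ of order $O(D^2)$, and that this remains true under all sufficiently
close specializations of the field of definition. In section 5 Philippon's
criterion turns these facts into a lower bound for the defect.

\medskip\noindent
{\bf Theorem C.} \emph{Let $\omega\in\C^\times$ and let
$\Lambda_1,\Lambda_2\subset\omega\Qb^{\,h}$ be lattices in $\C^h$ with a common
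field of definition of finite transcendence degree $t$. If $\Hom(B_1,B_2)=0$,
then the defect of every correspondence between $\Lambda_1$ and $\Lambda_2$
satisfies}
$$
s\ge\frac{h}{2(t+1)} .
$$

The Main Theorem and its Corollary follow in section 6 from a comparison of
Theorems A and C. The appendix states Philippon's multiplicity estimate and his
criterion for algebraic independence in the forms we use.

\section{Lattices and correspondences}

We write $\Qb$ for the field of algebraic numbers in $\C$. For complex abelian
varieties and theta functions we follow \cite{BL}.

\nn{\bf Definition.} Let $\Lambda\subset\C^h$ be a lattice. An algebraically
closed field $\F\subset\C$ is a \emph{field of definition} of $\Lambda$ if there
are an abelian variety $A$ over $\F$ and an $\F$-basis of its invariant
differentials with period lattice $\Lambda$.

\medskip
In this case $A(\C)=\C^h/\Lambda$, and the derivations $\partial/\partial z_i$
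are defined over $\F$. A field of definition of several lattices is one of their
direct sum.

\nn\label{rem:elliptic}{\bf Remark.} Let $h=1$. By the Weierstrass equation,
every algebraically closed field that contains $g_2(\Lambda)$ and $g_3(\Lambda)$
is a field of definition of $\Lambda$. We have
$$
g_2(\omega\Lambda(\tau))=\Big(\frac{2\pi i}{\omega}\Big)^4\frac{E_4(\tau)}{12},
\qquad
g_3(\omega\Lambda(\tau))=-\Big(\frac{2\pi i}{\omega}\Big)^6\frac{E_6(\tau)}{216}.
$$
For $\omega=2\pi i$ these numbers lie in $\Q(E_4(\tau),E_6(\tau))$. Now let
$\omega^2=2\pi i$ and $j(\tau)\ne0,1728$. The identities $j'=-2\pi i\,jE_6/E_4$
and $(j-1728)/j=E_6^2/E_4^3$ give
$$
g_2=\frac{j'^2}{12\,j\,(j-1728)},\qquad g_3=\frac{j'^3}{216\,j^2(j-1728)} .
$$

\nn{\bf Definition.} Let $\Lambda_1,\Lambda_2\subset\C^h$ be lattices. A
\emph{correspondence} between them is a subgroup
$\Gamma\subset\Lambda_1\oplus\Lambda_2$ of rank $2h$ whose two projections are
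injective. We denote by $V$ its real span in $\C^{2h}$ and put
$$
W=V+iV,\qquad V_0=V\cap iV .
$$
The \emph{defect} of $\Gamma$ is $s=\dim_\C W-h$.

\nn\label{lem:corr}{\bf Lemma.} \emph{The space $W$ projects onto both factors
$\C^h$, and $V_0$ is a complex subspace of real codimension $2s$ in $V$.}

\pf The projections of $\Gamma$ have finite index in $\Lambda_1$ and
$\Lambda_2$, so already $V$ projects onto both factors. Moreover
$\dim_\R V_0=2\dim_\R V-\dim_\R W=2h-2s$.\done

\section{Correspondences of small defect}

Let $a_1,\dots,a_n\in\Q^k$. For $I\subset\{1,\dots,n\}$ we set
$$
\mathcal U_\delta(I)=\big\{(p(a_i))_{i\in I}:\ p\in\Q[X_1,\dots,X_k],\
\deg p\le\delta\big\}\subset\Q^I
$$
and $\rho_\delta(I)=\dim\mathcal U_\delta(I)$, with $\rho_{-1}(I)=0$. Thus
$\rho_\delta(I)$ is the rank of the evaluation functionals at the $a_i$,
$i\in I$, on the polynomials of degree at most $\delta$.

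The first lemma is a classical property of Hilbert functions, going back to
Macaulay. We include the short proof.

\nn\label{lem:hilbert}{\bf Lemma.} \emph{For $\delta\ge0$ one has
$\delta\,\rho_\delta(I)\le(\delta+k)\,\rho_{\delta-1}(I)$.}

\pf Fix a monomial order that refines the total degree. Call a monomial standard
if it is not the leading monomial of a polynomial vanishing at all $a_i$,
$i\in I$. Divisors of standard monomials are standard, and the standard
monomials of degree at most $\delta$ give a basis of $\mathcal U_\delta(I)$.

Let $S_\delta$ be the set of $\alpha=(\alpha_0,\dots,\alpha_k)\in\Z_{\ge0}^{k+1}$
with sum $\delta$ for which $X_1^{\alpha_1}\cdots X_k^{\alpha_k}$ is standard.
Then $|S_\delta|=\rho_\delta(I)$. Lowering a positive entry of
$\alpha\in S_\delta$ by one gives an element of $S_{\delta-1}$. Hence
$$
\delta\,|S_\delta|=\sum_{l=0}^k\sum_{\alpha\in S_\delta}\alpha_l
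\le\sum_{l=0}^k\sum_{\alpha\in S_{\delta-1}}(\alpha_l+1)
=(\delta+k)\,|S_{\delta-1}| .
$$
\done

\nn\label{lem:bases}{\bf Lemma.} \emph{If $n\ge2\binom{\delta+k}{k}$, there are
disjoint non-empty sets $I_1,I_2$ such that, with $I=I_1\cup I_2$, both
projections $\mathcal U_\delta(I)\to\Q^{I_\nu}$ are bijective.}

\pf The full index set satisfies $|I|\ge2\rho_\delta(I)$. Let $I$ be a minimal
non-empty set with this property. Then $|I|\ge2$, and $|J|<2\rho_\delta(J)$ for
every non-empty proper subset $J$. Taking $|J|=|I|-1$ we get
$|I|=2\rho_\delta(I)$.

By a theorem of Horn \cite{Ho}, a finite family of vectors can be partitioned
into two linearly independent families if the size of each subfamily is at most
twice its rank. We apply this to the evaluation functionals indexed by $I$. Each
of the two parts has at most $\rho_\delta(I)$ elements, hence exactly that many.
So both are bases of the dual of $\mathcal U_\delta(I)$.\done

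\noindent{\bf Proof of Theorem A.} There are a matrix
$T(X)=\beta_0+X_1\beta_1+\dots+X_k\beta_k$ with $\beta_l\in M_g(\C)$ and points
$a_i\in\Q^k$ such that $\tau_i=T(a_i)$. Choose $I=I_1\cup I_2$ as in Lemma
\ref{lem:bases}, so that $h=g\rho_\delta(I)$. Consider the $\C$-linear map
$$
\varphi:\big(\mathcal U_\delta(I)\otimes\C^g\big)^2\longrightarrow(\C^g)^I,
\qquad(x,y)\longmapsto(x_i+\tau_iy_i)_{i\in I}.
$$
For each $i$ the map $(x_i,y_i)\mapsto x_i+\tau_iy_i$ is a bijection from
$\Q^{2g}$ to $\Lambda(\tau_i)\otimes\Q$. Therefore the $\Q$-space
$\varphi\big((\mathcal U_\delta(I)\otimes\Q^g)^2\big)$ projects bijectively onto
both $\Lambda_\nu\otimes\Q$. Its intersection $\Gamma$ with
$\Lambda_1\oplus\Lambda_2$ is a correspondence, and $W$ is the image of
$\varphi$.

Since $T$ has degree at most one, for
$y\in\mathcal U_{\delta-1}(I)\otimes\C^g$ the vector $x=(-\tau_iy_i)_{i\in I}$
lies in $\mathcal U_\delta(I)\otimes\C^g$. The pairs $(x,y)$ so obtained belong
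to the kernel of $\varphi$. With Lemma \ref{lem:hilbert} we find
$$
s=\dim W-h\le g\big(\rho_\delta(I)-\rho_{\delta-1}(I)\big)
\le\frac{k}{\delta+k}\,h .
$$
\done

\section{Theta functions along a correspondence}

Let $B=B_1\times B_2$ carry an ample line bundle with hermitian form $H$, linear
in the first variable. We write $|z|^2=H(z,z)$. The normalized theta functions
of the bundle are the entire functions on $\C^{2h}$ with
$$
\theta(z+\lambda)=\chi(\lambda)
\exp\big(\pi H(z,\lambda)+\tfrac\pi2|\lambda|^2\big)\,\theta(z)
\qquad(\lambda\in\Lambda_1\oplus\Lambda_2),
$$
where $\chi$ is the semicharacter of the bundle. The function
$|\theta(z)|\exp(-\frac\pi2|z|^2)$ is periodic, hence bounded.

Multiplying all $\theta_a$ by one constant changes the bound in Theorem B by a
factor $\exp(O(D))$. This is harmless because $h>s+1$. So we may assume
$|\theta_0(z)|+\dots+|\theta_{2h}(z)|\le\exp(\frac\pi2|z|^2)$.

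Let $P$ be a form of degree $D\ge1$ whose coefficients have absolute value at
most $1$. We put
$$
\Phi=P(\theta_0,\dots,\theta_{2h}),\qquad
\|\Phi\|(z)=|\Phi(z)|\exp\big(-\tfrac{\pi D}{2}|z|^2\big),\qquad
\mu=\max_V\|\Phi\| .
$$
Then $\|\Phi\|\le1$ on $\C^{2h}$. The maximum exists because $\|\Phi\|$ is
$\Gamma$-periodic and $V/\Gamma$ is compact. The constants below depend only on
$\Gamma$ and $H$.

\nn\label{lem:lines}{\bf Lemma.} \emph{For $v,x\in V$ there is an entire function
$\psi$ of one variable with}
\begin{equation}\label{eq:psi}
|\psi(\zeta)|=\|\Phi\|(v+\zeta x)\,\exp\big(\pi D|x|^2(\Ima\zeta)^2\big).
\end{equation}
\emph{For $R>0$ and $|\Ima\zeta|<R$ it satisfies}
\begin{equation}\label{eq:three}
|\psi(\zeta)|\le\mu^{1-|\Ima\zeta|/R}\exp\big(\pi D|x|^2R\,|\Ima\zeta|\big).
\end{equation}

\pf Take
$$
\psi(\zeta)=\Phi(v+\zeta x)
\exp\Big(-\tfrac{\pi D}{2}\big(|v|^2+2\zeta H(x,v)+\zeta^2|x|^2\big)\Big).
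$$
Then \eqref{eq:psi} follows from $|\zeta|^2-\Rea\zeta^2=2(\Ima\zeta)^2$. In
particular $\psi$ is bounded in horizontal strips. We have $|\psi|\le\mu$ on the
real axis and $|\psi|\le\exp(\pi D|x|^2R^2)$ on the lines $\Ima\zeta=\pm R$.
The three lines theorem gives \eqref{eq:three}.\done

\nn\label{prop:net}{\bf Proposition.} \emph{There is a constant $c_1$ with the
following property. For all $D\ge1$ and $U\ge2$ there is a set
$\mathcal N\subset V$ with at most $c_1D^hU^s$ elements such that every $\Phi$
as above satisfies}
$$
\mu\le\max\Big(e^{-U},\ 2\max_{\mathcal N}\|\Phi\|\Big).
$$

\pf Put $\eta=1/560$ and write $V=V_0\oplus V_1$ with a real subspace $V_1$. By
Lemma \ref{lem:corr} the summands have real dimensions $2h-2s$ and $2s$. Fix
balls $\Omega_0\subset V_0$ and $\Omega_1\subset V_1$ with
$\Omega_0+\Omega_1+\Gamma=V$. Choose an $\eta D^{-1/2}$-dense subset
$\mathcal N_0$ of $\Omega_0$ with $O(D^{h-s})$ elements, and an
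$\eta(DU)^{-1/2}$-dense subset $\mathcal N_1$ of $\Omega_1$ with $O((DU)^s)$
elements. The set $\mathcal N=\mathcal N_0+\mathcal N_1$ has the required size.

Suppose that $\mu>e^{-U}$. We claim that for all $v\in V$
\begin{equation}\label{eq:step}
\big|\,\|\Phi\|(v+x)-\|\Phi\|(v)\,\big|\le\mu/4
\end{equation}
in each of the two cases
$$
\text{(i)}\quad x\in V_0,\ \ |x|\le\eta D^{-1/2};\qquad\qquad
\text{(ii)}\quad x\in V_1,\ \ |x|\le\eta(DU)^{-1/2}.
$$
We bound the function $\psi$ of Lemma \ref{lem:lines} on the disc
$|\zeta|\le1/\eta$. In case (i) the point $v+\zeta x$ stays in $V$, so
\eqref{eq:psi} gives $|\psi|\le e^\pi\mu$. In case (ii) we use \eqref{eq:three}
with $R=U/\eta$ and get
$$
|\psi|\le\mu^{1-1/U}e^\pi\le e^{\pi+1}\mu .
$$
In both cases $|\psi|\le70\mu$ on the disc. Schwarz's lemma yields
$|\psi(1)-\psi(0)|\le140\mu\eta=\mu/4$, and \eqref{eq:step} follows from
\eqref{eq:psi}.

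The maximum $\mu$ is attained in $\Omega_0+\Omega_1$. From there one step of
type (i) and one of type (ii) lead to a point of $\mathcal N$. At this point
$\|\Phi\|\ge\mu/2$.\done

\noindent{\bf Proof of Theorem B.} Let $U=3\gamma D^{h/(s+1)}$, where $\gamma>0$
is fixed so small that
$$
6c_1(3\gamma)^{s+1}<\frac{\log2}{(2h)!}.
$$
Let $D$ be so large that $U\ge2$, and take $\mathcal N$ from Proposition
\ref{prop:net}.

There are at least $D^{2h}/(2h)!$ monomials of degree $D$ in $2h+1$ variables.
To each form of degree $D$ with coefficients in $\{0,1\}$ we attach the numbers
$\Phi(v)\exp(-\frac{\pi D}2|v|^2)$, $v\in\mathcal N$. They lie in the unit disc,
which is covered by at most $(6e^U+1)^2\le e^{6U}$ squares of side $e^{-U}/3$.
By the choice of $\gamma$,
$$
6U\,|\mathcal N|\le6c_1D^hU^{s+1}<\frac{D^{2h}}{(2h)!}\log2 .
$$
So two different forms give the same square for every $v\in\mathcal N$. Their
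difference $P$ has coefficients in $\{0,1,-1\}$ and satisfies
$\|\Phi\|\le e^{-U}/2$ on $\mathcal N$. Proposition \ref{prop:net} gives
$\mu\le e^{-U}$.

Every $w\in W$ with $|w|\le1$ can be written as $v+ix$ with $v,x\in V$ and
$|x|=O(1)$. From \eqref{eq:psi} and \eqref{eq:three}, with $\zeta=i$ and $R=2$,
we obtain
$$
|\Phi(w)|\le e^{\pi D/2}\,|\psi(i)|\le\exp\big(-U/2+O(D)\big).
$$
Since $h>s+1$, this is at most $e^{-U/3}$ for large $D$.\done

\section{Specializations and multiplicities}

In this section and the next we assume the hypotheses of Theorem C and fix a
correspondence $\Gamma$. We regard $B_1$, $B_2$ and $B=B_1\times B_2$ as abelian
varieties over the given field of definition $\F$.

\medskip\noindent
{\bf A model over a finitely generated ring}

\medskip
Let $\LL$ be the fourth power of a symmetric ample line bundle on $B$ over $\F$.
It is very ample. So we can choose an $\F$-basis $\theta_0,\dots,\theta_m$ of
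its sections such that $\theta_0(0)\ne0$, the functions
$f_a=\theta_a/\theta_0$, $1\le a\le m$, vanish at the origin, and
$f_1,\dots,f_{2h}$ are local coordinates there. Over $\C$ we identify the
$\theta_a$ with normalized theta functions.

Since $\omega^{-1}\Gamma\subset\Qb^{\,2h}$, the space $W$ has a basis of vectors
with algebraic coordinates. Let $\partial_1,\dots,\partial_{h+s}$ be the
derivations along these vectors. They are defined over $\F$ and preserve the
affine coordinate ring $\F[f_1,\dots,f_m]$ of the open set $\theta_0\ne0$.

By spreading out (\cite{EGA}, \S8), all these data descend to a finitely
generated ring $\mathcal R=\Z[\xi_1,\dots,\xi_b]\subset\F$. More precisely, we
may assume the following.
\begin{itemize}
\item $B_1$ and $B_2$ extend to abelian schemes over $\mathcal R$, and their
given differentials extend to bases of the invariant differentials.
\item $\LL$ extends to the fourth power of a symmetric relatively ample line
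bundle, and the $\theta_a$ extend to sections of it. On every fibre
$\theta_0(0)\ne0$, all $f_a$ vanish at the origin, and $f_1,\dots,f_{2h}$ are
local coordinates there.
\item $\mathcal R$ contains the coordinates of the chosen basis of $W$. There
are polynomials $Q_{la}\in\Z[\Xi_1,\dots,\Xi_b,Y_1,\dots,Y_m]$ such that, over
$\mathcal R$,
\begin{equation}\label{eq:ode}
\partial_lf_a=Q_{la}(\xi,f_1,\dots,f_m).
\end{equation}
\end{itemize}
Repeating generators if necessary, we assume $b>t$.

Let $Z\subset\C^b$ be the zero set of the ideal of relations among
$\xi_1,\dots,\xi_b$ in $\Z[\Xi]$. A point $\xi'\in Z$ is a homomorphism
$\mathcal R\to\C$ and defines a fibre $B'=B_1'\times B_2'$. We uniformize $B'$ by
$\C^{2h}$ by means of the specialized differentials.

The point $\xi$ lies over the generic point of
$\operatorname{Spec}(\mathcal R\otimes\Q)$, so it is a smooth point of $Z$. Over
a small contractible neighbourhood $Z_0$ of $\xi$ in $Z$ we trivialize the
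integral homology of the two families. The period matrices
$\Pi_\nu(\xi')\in M_{h\times2h}(\C)$ are then holomorphic in $\xi'$. After
shrinking $Z_0$ we have
\begin{equation}\label{eq:periods}
\Pi_\nu(\xi')=\Pi_\nu(\xi)+O(|\xi'-\xi|).
\end{equation}
Also the hermitian forms $H'$ of $\LL$ on the fibres, written in lattice
coordinates, are uniformly equivalent to the standard form on $\R^{4h}$.
Algebraic elements of $\mathcal R$ are constant on $Z_0$. Hence on each of these
fibres the $\partial_l$ are the derivations along the same basis of
$W\subset\C^{2h}$.

Degrees of subvarieties are taken with respect to $\LL$. From now on constants
may depend on all the data chosen so far.

\medskip\noindent
{\bf Abelian subvarieties of nearby fibres}

\nn\label{lem:product}{\bf Lemma.} \emph{Let $\sigma>0$ and let $N$ be
sufficiently large. If $\xi'\in Z$ and $|\xi'-\xi|\le e^{-N}$, then every
abelian subvariety $C\subset B'$ with $\deg C\le N^\sigma$ is a product
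$C_1\times C_2$ with $C_\nu\subset B'_\nu$.}

\pf For large $N$ we have $\xi'\in Z_0$. We may assume $C\ne0$. Let $\Lambda'$
and $\Lambda_C$ be the lattices of $B'$ and $C$, and let $p$ be the
$H'$-orthogonal projection onto the tangent space of $C$. The integral
alternating form $\Ima H'$ has determinant
$$
\Delta=\Big(\frac{\deg C}{(\dim C)!}\Big)^2\le N^{2\sigma}
$$
on $\Lambda_C$. For $\lambda\in\Lambda'$ the linear form
$\Ima H'(p\lambda,\cdot)$ agrees with $\Ima H'(\lambda,\cdot)$ on $\Lambda_C$,
so it is integral there. By Cramer's rule $\Delta p\lambda\in\Lambda_C$. Thus
$\Delta p$ is an endomorphism of $B'$. Since $p$ has norm $1$ for $H'$, the
integer matrix of $\Delta p$ has entries $O(N^{2\sigma})$.

Let $M\in M_{2h}(\Z)$ be the block of this matrix that describes the component
$B_1'\to B_2'$. As this component is $\C$-linear, all minors of order $h+1$ of
$$
\begin{pmatrix}\Pi_1(\xi')\\ \Pi_2(\xi')M\end{pmatrix}
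$$
vanish. By \eqref{eq:periods} the same minors at $\xi$ have absolute value at
most $N^{O(1)}e^{-N}$. After division by $\omega^{h+1}$ they lie in a fixed
number field, have bounded denominators, and have conjugates of size
$N^{O(1)}$. Taking norms, we see that they vanish when $N$ is large.

Since $\Pi_1(\xi)$ has rank $h$, the rows of $\Pi_2(\xi)M$ are therefore linear
combinations of those of $\Pi_1(\xi)$. So $M$ defines a homomorphism
$B_1\to B_2$, whence $M=0$. By Poincar\'e reducibility we also have
$\Hom(B_2,B_1)=0$, and the other off-diagonal block vanishes in the same way.
Hence $p$ is block diagonal, and its image is a product.\done

\nn\label{prop:mult}{\bf Proposition.} \emph{There is a constant $c_2$ such that
the following holds for all large $N$. Let $P$ be a non-zero form of degree $D$
in $2h+1$ variables, with $1\le D\le N$. Let $\xi'\in Z$ with
$|\xi'-\xi|\le e^{-N}$. Then on $B'$ one has
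$$
\partial^\alpha P(1,f_1,\dots,f_{2h})(0)\ne0
$$
for some multi-index $\alpha$ with $|\alpha|\le c_2D^2$.}

\pf Since $f_1,\dots,f_{2h}$ are local coordinates on $B'$, the section
$P(\theta_0,\dots,\theta_{2h})$ of $\LL^D$ is not zero. Suppose that the
derivatives in question vanish for $|\alpha|\le2hT$, where $T\ge1$ is an
integer. Theorem \ref{thm:zero} gives an abelian subvariety $C\ne B'$ with
\begin{equation}\label{eq:obstruction}
\binom{T+r}{r}\deg C\le2^{2h}\deg B\cdot D^{\codim C},
\end{equation}
where $r$ is the dimension of the image of $W$ in the tangent space of $B'/C$.

For large $N$ this implies $\deg C\le N^{2h+1}$. So $C=C_1\times C_2$ by Lemma
\ref{lem:product}. By Lemma \ref{lem:corr} the space $W$ maps onto the tangent
spaces of both $B_\nu'/C_\nu$. Therefore
$$
r\ge\max_{\nu}\dim(B'_\nu/C_\nu)\ge\tfrac12\codim C>0 .
$$
Now \eqref{eq:obstruction} gives $T^r\le(2h)!\,2^{2h}\deg B\cdot D^{2r}$. Hence
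$T\le(2h)!\,2^{2h}\deg B\cdot D^2$, which proves the claim.\done

\section{The lower bound for the defect}

\nn\label{prop:weak}{\bf Proposition.} \emph{Under the hypotheses of Theorem C,
every correspondence satisfies $h\le2(s+1)(t+1)$.}

\pf Assume the contrary and fix $\kappa$ with
$$
t+1<\kappa<\frac{h}{2(s+1)} .
$$
In particular $s<h-1$. Let $N$ be a large integer and put
$D=\lfloor\sqrt N/\log N\rfloor$. Then
\begin{equation}\label{eq:sizes}
D^2\log D=o(N),\qquad N^\kappa=o\big(D^{h/(s+1)}\big).
\end{equation}
Let $P$ be the form that Theorem B gives for $\theta_0,\dots,\theta_{2h}$.

\medskip\noindent
{\bf 1.} We express the derivatives at the origin as polynomials in $\xi$.
Consider the derivations $\mathcal D_l=\sum_aQ_{la}\,\partial/\partial Y_a$ of
$\Z[\Xi,Y]$. For $|\alpha|\le c_2D^2$ put
$$
P_\alpha(\Xi)=\Big(\mathcal D_1^{\alpha_1}\cdots\mathcal D_{h+s}^{\alpha_{h+s}}
P(1,Y_1,\dots,Y_{2h})\Big)\Big|_{Y=0}\in\Z[\Xi].
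$$
By \eqref{eq:ode}, for every $\xi'\in Z$ we have on the fibre $B'$
\begin{equation}\label{eq:values}
P_\alpha(\xi')=\partial^\alpha P(1,f_1,\dots,f_{2h})(0).
\end{equation}

The length of a polynomial is the sum of the absolute values of its
coefficients. The length of $P$ is at most $(D+1)^{2h}$. Applied to a polynomial
of total degree $q$, each $\mathcal D_l$ raises the degree by $O(1)$ and
multiplies the length by $O(q)$. Hence $P_\alpha$ has degree $O(D^2)$ and length
at most $\exp(O(D^2\log D))$. By \eqref{eq:sizes}, for large $N$ its degree is
at most $N$ and its length is at most $e^N$.

\medskip\noindent
{\bf 2.} We estimate the values at $\xi$. On a fixed small polydisc about the
origin of $W$ the function $\theta_0$ is bounded away from zero. There
$P(1,f_1,\dots,f_{2h})=P(\theta_0,\dots,\theta_{2h})/\theta_0^D$. Theorem B,
Cauchy's inequalities and \eqref{eq:sizes} give, for large $N$,
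$$
|P_\alpha(\xi)|\le\exp\big(-\gamma D^{h/(s+1)}+O(D^2\log D)\big)
\le\exp(-N^\kappa).
$$

\medskip\noindent
{\bf 3.} We adjoin to the $P_\alpha$ a fixed finite set of generators of the
ideal of relations among $\xi_1,\dots,\xi_b$. They vanish at $\xi$, and for
large $N$ they satisfy the same bounds for degree and length. A common zero of
the enlarged family lies in $Z$. By \eqref{eq:values} and Proposition
\ref{prop:mult} there is none with $|\xi'-\xi|\le e^{-N}$.

Theorem \ref{thm:criterion} now shows that $\Q(\xi_1,\dots,\xi_b)$ has
transcendence degree greater than $t$. This is impossible, since this field is
contained in $\F$.\done

\noindent{\bf Proof of Theorem C.} Let $u\ge1$ be an integer. The lattices
$\Lambda_1^{\oplus u}$ and $\Lambda_2^{\oplus u}$ in $\C^{uh}$ satisfy the
hypotheses of Theorem C with the same field $\F$. The group $\Gamma^{\oplus u}$
is a correspondence of defect $us$ between them. Proposition \ref{prop:weak}
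gives
$$
uh\le2(us+1)(t+1).
$$
We divide by $u$ and let $u$ tend to infinity.\done

\section{Proof of the Main Theorem}

We first combine Theorems A and C. Put $A(\tau)=\C^g/\Lambda(\tau)$.

\nn\label{thm:rank}{\bf Theorem.} \emph{Let $\tau_1,\dots,\tau_n\in\HH_g$ have
algebraic entries and lie in an affine $\Q$-subspace of $M_g(\C)$ of dimension
$k\ge1$. Assume $\Hom(A(\tau_i),A(\tau_l))=0$ for $i\ne l$. Let
$\omega\in\C^\times$, and suppose that the lattices $\omega\Lambda(\tau_i)$ have
a common field of definition of finite transcendence degree $t$. Then}
\begin{equation}\label{eq:rank}
\delta+k\le2k(t+1)\quad\text{\emph{for every integer }}\delta\ge0
\text{\emph{ with }}n\ge2\binom{\delta+k}{k}.
\end{equation}
\emph{In particular $n<2(6t+9)^k$.}

\pf Take $\Lambda_1$, $\Lambda_2$ and the correspondence from Theorem A, and
multiply them by $\omega$. This does not change the defect. Since $I_1$ and
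$I_2$ are disjoint, we have $\Hom(B_1,B_2)=0$. Theorems A and C give
$$
\frac{h}{2(t+1)}\le s\le\frac{kh}{\delta+k},
$$
which is \eqref{eq:rank}. The first inequality in \eqref{eq:rank} fails for
$\delta=(2t+1)k+1$. Using $\binom{a}{k}\le(3a/k)^k$ we conclude that
$$
n<2\binom{(2t+2)k+1}{k}\le2(6t+9)^k .
$$
\done

\noindent{\bf Proof of the Main Theorem.} Let $A$ be one of the abelian
varieties in question, and assume first that it is simple. There is an isogeny
over $\F$ from a principally polarized abelian variety onto $A$. The pulled back
differentials still have their periods in $K$. So we may assume that $A$ is
principally polarized.

For a suitable symplectic basis of the homology, the period matrix is
$(\Omega_1,\Omega_2)$ with $\Omega_1\in\GL_g(K)$ and
$\tau=\Omega_1^{-1}\Omega_2\in\HH_g\cap M_g(K)$. As $K\subset\F$, we may change
the basis of differentials by $\Omega_1^{-1}$. Thus $\F$ is a field of
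definition of $\Lambda(\tau)$.

The symmetric matrices in $M_g(K)$ form a $\Q$-space of dimension $dg(g+1)/2$.
Non-isogenous simple abelian varieties over $\F$ admit no non-zero homomorphism
over $\F$, and hence none over $\C$. So Theorem \ref{thm:rank} with $\omega=1$
gives the stated bound for the number of simple classes.

A general $A$ is isogenous to a product of simple abelian subvarieties defined
over $\F$. On each of them a subset of the given differentials restricts to a
basis, and its periods lie in $K$. The simple case in dimensions $1,\dots,g$
therefore leaves finitely many possibilities for the isogeny class of $A$.\done

\noindent{\bf Proof of the Corollary.} The elliptic curves $A(\tau_i)$ are
pairwise non-isogenous, and $j(\tau_i)\ne0,1728$. Let $\F$ be the algebraic
closure of either of the two fields, and let $t$ be its transcendence degree. By
Remark \ref{rem:elliptic}, $\F$ is a field of definition of all
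$\omega\Lambda(\tau_i)$, where $\omega^2=2\pi i$ for the first field and
$\omega=2\pi i$ for the second.

Theorem \ref{thm:rank} with $k=d$ gives $n<2(6t+9)^d$, which is the first
assertion. For the second we may assume $n\ge2$. We use \eqref{eq:rank} with
$k=1$ and $\delta=\lfloor n/2\rfloor-1$, and get
$t\ge\frac12\lfloor n/2\rfloor-1\ge(n-5)/4$.\done

\nn{\bf Example.} Let $\lambda$ be a real algebraic irrational number, of any
degree, and put $\tau_l=i+l\lambda$ for $l=1,\dots,n$. Choose a conjugate
$\lambda'\ne\lambda$. The four embeddings of $\Q(i,\lambda)$ that send $\lambda$
to $\lambda$ or $\lambda'$ map $\tau_l$ to $\pm i+l\lambda$ and
$\pm i+l\lambda'$. Taken in a fixed order, these four numbers have cross ratio
$$
-\frac{4}{l^2(\lambda-\lambda')^2}.
$$
This cross ratio is invariant under $\GL_2(\Q)$, so the $\tau_l$ are pairwise
inequivalent. They are not quadratic, since their field contains $i$ and
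$\lambda$. Hence at least $(n-5)/4$ of the $2n$ numbers
$$
j(i+l\lambda),\quad j'(i+l\lambda)\qquad(1\le l\le n)
$$
are algebraically independent.

\appendix
\section{Two theorems of Philippon}

The first result is the case of one point on an abelian variety of
\cite[Th\'eor\`eme 2.1]{P2}. The number $2$ in it is the degree of the addition
laws, for which see \cite{LR}. What matters in section 4 is that the constant
does not depend on the moduli of the variety.

\nn\label{thm:zero}{\bf Theorem.} \emph{Let $A$ be a complex abelian variety of
dimension $G$, let $\LL$ be the fourth power of a symmetric ample line bundle on
$A$, and let $W$ be a subspace of $\operatorname{Lie}A$. Let $D,T\ge1$ be
integers. Suppose that a non-zero section of $\LL^D$ vanishes at the origin
together with all its derivatives along $W$ of order at most $GT$. Then there is
an abelian subvariety $C\ne A$ such that, with
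$r=\dim W/(W\cap\operatorname{Lie}C)$,}
$$
\binom{T+r}{r}\,\deg_\LL C\cdot D^{\dim C}\le\deg_\LL A\cdot(2D)^G .
$$

The second result is a special case of \cite[Th\'eor\`eme 2.11]{P1}.

\nn\label{thm:criterion}{\bf Theorem.} \emph{Let $\xi\in\C^b$, let $t$ be an
integer with $0\le t<b$, and let $\kappa>t+1$. Suppose that for every large
integer $N$ there is a finite family of polynomials in $\Z[\Xi_1,\dots,\Xi_b]$
with the following properties.}
\begin{itemize}
\item[(i)] \emph{Each has degree at most $N$ and length at most $e^N$.}
\item[(ii)] \emph{Each has absolute value at most $\exp(-N^\kappa)$ at $\xi$.}
\item[(iii)] \emph{They have no common zero $\xi'\in\C^b$ with
$|\xi'-\xi|\le e^{-N}$.}
\end{itemize}
\emph{Then $\Q(\xi_1,\dots,\xi_b)$ has transcendence degree at least $t+1$.}

\addcontentsline{toc}{section}{\bf Bibliography}
\end{document}
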